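# Toric optimal destabilizers are Lipschitz, but need not be piecewise affine

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that optimizers of Inoue's toric non-archimedean μ-entropy exist and are Lipschitz up to the boundary, in every dimension, at every temperature $T\in\mathbb R$, and on every polytope. As $T\to\infty$, the rescaled optimizers converge uniformly to Székelyhidi's optimal destabilizer. We then construct smooth toric surfaces on which these functions are not piecewise affine. This disproves Inoue's crystal conjecture at every temperature and answers the corresponding question of Székelyhidi.

## 1. Introduction

### Setting

Let $P\subset\mathbb R^n$ be a compact convex set with nonempty interior, and let $\mu$ be Lebesgue measure. Let $\sigma$ be a finite Borel measure on $\partial P$ with $\sigma\ge\rho\,\mathcal H^{n-1}|_{\partial P}$ for some $\rho>0$. We call $(P,\sigma)$ *admissible*, and write $V=\mu(P)$ and $S=\sigma(\partial P)$. The *data* are $n$ and upper bounds for $S$, $1/\rho$, the diameter and the reciprocal of the inradius. For a measure $\nu$ we write $\nu(\phi)=\int\phi\,d\nu$.

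The main example is a polytope with rational facet normals and its *lattice measure*, which has density $1/|v|$ on the facet with primitive normal $v$. Lattice Delzant polygons correspond to smooth polarized toric surfaces.

A *state* is a function $u=e^q$, where $q:P\to(-\infty,\infty]$ is lower semicontinuous (lsc) and convex, and $\int_Pu\,d\mu=V$. For $T\in\mathbb R$ put
$$E_T(u)=\sigma(u)+T\operatorname{Ent}(u),\qquad \operatorname{Ent}(u)=\int_Pu\log u\,d\mu,\qquad c_T=V^{-1}\inf_{\text{states}}E_T,$$
with $E_T(u)=+\infty$ if either integral is infinite. Then $E_T/V$ is Inoue's free μ-energy [I]. If the state $e^q$ minimizes $E_T$, we call $q$ an *optimizer*. Up to additive constants, the optimizers are the maximizers of the toric non-archimedean $\mu^\lambda$-entropy with $\lambda=-2\pi T$.

Székelyhidi's problem [Sz], in the form given in [LSY], is to minimize
$$\Psi(f)=\sigma(f)+\tfrac12\int_Pf^2\,d\mu$$
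over lsc convex $f$. Denote the unique minimizer by $f_\infty$. In the K-unstable case, $\Phi=S/V+f_\infty$ is the optimal destabilizer: it minimizes the $L^2$-normalized Donaldson–Futaki invariant.

### Previously known results

For a *simple* polytope with constant positive density on each facet, Inoue's main theorem [I, Theorem 1.1] states the following.

- A minimizer $u\in L^{n/(n-1)}$ exists for every $T$.
- It is unique for $T>0$. For $T=0$, exactly one minimizer has least $\operatorname{Ent}$.
- If $n=2$ and $T=0$, every minimizer is bounded and continuous.

I know of no stronger result for this problem. Inoue conjectures that every optimizer is piecewise affine (the *crystal conjecture*, [I, §3.3]), and that $T\log u_T$ converges in $L^2$ to the optimal destabilizer as $T\to\infty$ [I, §3.1.3]. He also asks whether minimizers are unique at $T=0$ [I, §3.1.2].

Székelyhidi [Sz] proved existence and uniqueness of $\Phi$, and raised the question whether it is piecewise affine. Li–Lian–Sheng [LLS] proved that it is bounded. Li–Sheng–Yao [LSY, Theorem 1] proved that it is Lipschitz, and record the piecewise affine question as open (October 2026). Tian–Zhang [TZ] construct a K-semistable toric surface on which a smooth non-affine convex function has zero Donaldson–Futaki invariant. On that surface $\Phi=0$.

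### New results

**Theorem A.** Let $(P,\sigma)$ be admissible and $T\in\mathbb R$. Optimizers exist, and every optimizer satisfies
$$\|q\|_{L^\infty(P)}+\operatorname{Lip}_P(q)\le C,$$
where $C$ depends only on the data and an upper bound for $|T|$. For $T>0$ the minimizer $u_T$ is unique. For $T=0$ exactly one minimizer has least $\operatorname{Ent}$.

This removes the simplicity assumption from Inoue's theorem. It also removes both restrictions $n=2$ and $T=0$ from the regularity statement, and strengthens its conclusion. In particular, the "mild regularity hypothesis" of [I, §4.3.2], that $u_T\in L^p(\sigma)$ for some $p>1$, always holds.

For $T>0$ put $f_T=T\log u_T-c_T$.

**Theorem B.** There is a constant $C$, depending only on the data, such that $\|f_T\|_\infty+\operatorname{Lip}(f_T)\le C$ for $1\le T\le\infty$, and
$$\|f_T-f_\infty\|_\infty+\|T\log u_T-\Phi\|_\infty\le C\,T^{-1/(n+1)}\qquad(1\le T<\infty).$$

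This proves Inoue's high-temperature conjecture, with uniform convergence and a rate.

Call a function *nowhere affine on $U$* if it is affine on no nonempty open subset of $U$.

**Theorem C.** Give every polygon its lattice measure.

1. For every $T_0>0$ there are a lattice Delzant polygon $P$ and an open disc $U\subset P$ such that $f_T$ is nowhere affine on $U$ for all $T_0\le T\le\infty$.
2. There are a lattice Delzant polygon $P$, an open disc $U\subset P$ and $T_1>0$ such that, for $|T|\le T_1$, every optimizer is nowhere affine on $U$. If rational vertices are allowed, $T_1$ can be arbitrarily large.

So the crystal conjecture fails at every temperature. The case $T=\infty$ gives a smooth polarized toric surface whose optimal destabilizer is not piecewise affine. The polygons come from an approximation argument, and we do not bound their number of edges.

**Proposition D.** There is a polygon, with constant positive density on each edge, on which $E_0$ has an infinite-dimensional family of minimizers. Some of them are not $C^1$.

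This answers Inoue's uniqueness question negatively in his setting of general edge densities. It also shows that "Lipschitz" in Theorem A cannot be replaced by $C^1$.

Theorems A and B follow from one inequality for Lipschitz truncations. For Theorem C we construct exact solutions whose graphs are curved ruled surfaces. We then show that any affine piece of a nearby solution would be a thin unstable quadrilateral, which is impossible.

## 2. Truncation and the proof of Theorem A

For an lsc convex $f\not\equiv\infty$ on $P$ and $h>0$, consider the classical Lipschitz envelope
$$f^{[h]}(x)=\min_{y\in P}\big(f(y)+h|x-y|\big),\qquad x\in\mathbb R^n.$$
It is convex and $h$-Lipschitz. On $P$ it satisfies $\min f\le f^{[h]}\le f$ and increases pointwise to $f$ as $h\to\infty$. Truncation also underlies the bounds for $f_\infty$ in [LLS, LSY]. We need the following quantitative, nonlinear form.

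**Lemma 1.** Let $0<h<k$, let $G\in C^1(\mathbb R)$ be increasing and convex, and put $w=G(f^{[k]})-G(f^{[h]})\geq 0$. Then
$$\text{(a)}\quad \rho h\int_P\big(G'(f^{[k]})-G'(f^{[h]})\big)d\mu\le\sigma(w),\qquad\text{(b)}\quad \rho h\int_Pw\,d\mu\le\operatorname{osc}_P(f^{[h]})\,\sigma(w).$$

*Proof.* Put $g=f^{[h]}$. Its mollifications are subharmonic and $h$-Lipschitz. Applying the divergence theorem to them and passing to the limit gives
$$\int_P\nabla\phi\cdot\nabla g\,d\mu\le\frac h\rho\,\sigma(\phi)\qquad\text{for every Lipschitz }\phi\ge0.\tag{1}$$

We claim that, at each $x\in P$ where $g$ and $f^{[k]}$ are differentiable,
$$\nabla w\cdot\nabla g\ge h^2\big(G'(f^{[k]})-G'(g)\big)\ge0,\qquad w|\nabla g|^2=h^2w.$$
If $f^{[k]}(x)=g(x)$, then $w$ attains its minimum $0$ at $x$, and the claim is clear.

Otherwise, a point $y$ realizing the minimum in $g(x)$ differs from $x$, and
$$f^{[k]}(x)>g(x)=f(y)+h|x-y|\ge f^{[k]}(y)+h|x-y|\ge g(y)+h|x-y|.$$
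Put $e=(x-y)/|x-y|$. Convexity gives $\nabla g(x)\cdot e\ge h$ and $\nabla f^{[k]}(x)\cdot e\ge h$. The first inequality forces $\nabla g(x)=he$, and the claim follows.

Now apply (1) to $\phi=w$ for (a), and to $\phi=w\,(g-\min_Pg)$ for (b). ∎

We also need some elementary bounds. Fix a ball $B(x_0,r_0)\subset P$ of maximal radius. For $x\in P$ and $0<\delta\le1$, the point $y=(1-\delta)x+\delta x_0$ is the centre of a ball of radius $\delta r_0$ in $P$. Hence $v(y)\le C\delta^{-n}\|v\|_{L^1}$ for convex $v$.

Use $y$ as a competitor in the envelope. Take first $v=e^q$ a state and $\delta=1/h$, and then $v=f$ and $\delta=h^{-1/(n+1)}$. For $h\ge1$ we obtain, on $P$,
$$q^{[h]}\le C+n\log h,\qquad f^{[h]}\le C(1+\|f\|_{L^1})\,h^{n/(n+1)}.\tag{2}$$
Integrating $f(x)\ge2f(\frac{x+z}2)-f(z)$ over $z\in P$ gives
$$\min_Pf\ge-(2^{n+1}+1)\|f\|_{L^1}/V.\tag{3}$$

### Proof of Theorem A

Let $|T|\le M$, and let $u=e^q$ be any state with $E_T(u)\le E_T(1)=S$. For $h\ge1$ put
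$$u^{[h]}=e^{q^{[h]}},\qquad m_h=V^{-1}\int_Pu^{[h]}d\mu\in(0,1],\qquad D_h=\sigma(u-u^{[h]}).$$
Let $h_i=2^ih$ and $w_i=u^{[h_{i+1}]}-u^{[h_i]}$. Lemma 1(a) with $G=\exp$ gives $\int_Pw_i\,d\mu\le\sigma(w_i)/(\rho h_i)$. Summing over $i\ge0$,
$$V(1-m_h)\le D_h/(\rho h).\tag{4}$$
By dominated convergence, $\operatorname{Ent}(u^{[h_i]})\to\operatorname{Ent}(u)$. Since $(x\log x)'=1+\log x$, (2) yields
$$(1+\min q)V(1-m_h)\le\operatorname{Ent}(u)-\operatorname{Ent}(u^{[h]})\le\sum_i(C+n\log h_{i+1})\int_Pw_i\,d\mu\le C\,\frac{1+\log h}{h}D_h.\tag{5}$$

*Step 1: $\sigma(u)\le C$.* If $T\ge0$, then $\sigma(u)\le S$, because $\operatorname{Ent}(u)\ge0$ by Jensen's inequality. If $T<0$, use (2) and (5) with a fixed large $h$ to get $|T|\operatorname{Ent}(u)\le C+\frac12\sigma(u)$. Then $E_T(u)\le S$ gives the bound.

*Step 2: $\min q\ge-C$.* By (4) and Step 1, $m_h\ge\frac12$ for a fixed $h$. Hence $\max_Pq^{[h]}\ge-\log2$, and so $q\ge-\log2-h\operatorname{diam}P$. For $T\ge0$ this bound is independent of $T$.

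*Step 3: truncation lowers the energy.* By (4), (5) and Step 2,
$$|\operatorname{Ent}(u)-\operatorname{Ent}(u^{[h]})|\le Ch^{-1}(1+\log h)D_h.$$
If $\int_Pv\,d\mu=mV$, then
$$E_T(v/m)=E_T(v)/m-TV\log m.\tag{6}$$
Since $|m\log m|\le1-m$ on $(0,1]$, we get
$$\begin{aligned}m_h\big(E_T(u^{[h]}/m_h)-E_T(u)\big)&\le E_T(u^{[h]})-E_T(u)+(1-m_h)(S+MV)\\&\le-\Big(1-C\,\frac{1+\log h}h\Big)D_h.\end{aligned}$$
Fix $h$, depending only on the data and $M$, so that the last bracket is at least $\frac12$. Then
$$E_T(u^{[h]}/m_h)\le E_T(u)-D_h/2.$$

The infimum may therefore be taken over states with $h$-Lipschitz logarithm. Each such logarithm vanishes somewhere, so these states form a compact subset of $C(P)$. Hence a minimizer exists.

If $u$ is any minimizer, then $D_h=0$, so $q=q^{[h]}$ almost everywhere by (4). Two lsc convex functions on $P$ that agree almost everywhere agree everywhere. This proves the estimate.

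Uniqueness follows as in [I]. Sums of log-convex functions are log-convex, $\sigma(u)$ is linear, and $\operatorname{Ent}$ is strictly convex. For $T=0$ the minimizers form a compact convex set, on which $\operatorname{Ent}$ has a unique minimum. ∎

### Critical functions

Call a continuous convex $f$ on $P$ *critical with parameters $(\beta,\tau,c)$* if the signed measure
$$\nu=e^{\beta f}\big(\sigma-(c-\tau f)\mu\big)$$
on $P$ satisfies $\nu(f)=0$, and $\nu(\phi)\ge0$ for every continuous convex $\phi$.

Such a measure annihilates affine functions. Hence, for a constant $C_0$, the function $f+C_0$ is critical with parameters $(\beta,\tau,c+\tau C_0)$.

Let $q$ be an optimizer. Differentiate (6) at $t=0$ along $v=e^{q+t\phi}$ for $t\ge0$, and along $v=e^{(1+t)q}$ for $|t|<1$. This is justified because $q$ is bounded. It shows that $q$ is critical with parameters $(1,T,c_T)$. For $T>0$ it follows that $f_T$ is critical with parameters $(1/T,1,0)$.

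## 3. Proof of Theorem B

For $0\le\beta\le1$ define
$$G_\beta(z)=\int_0^ze^{\beta y}dy,\qquad H_\beta(z)=\int_0^zye^{\beta y}dy,\qquad\Psi_\beta(f)=\sigma(G_\beta(f))+\int_PH_\beta(f)\,d\mu.$$
Then $\Psi_0=\Psi$. Let $\beta=1/T>0$ and write $e^{\beta f}=mu$, with $u$ a state and $m>0$. Then
$$\Psi_\beta(f)=T\big(mE_T(u)+TV(m\log m-m)\big)+\text{const}.$$
This is least when $u=u_T$ and $\log m=-c_T/T$. Thus $f=f_T$ minimizes $\Psi_\beta$.

**Uniform bounds.** Step 2 above and $0\le c_T\le S/V$ give $\beta f\ge-C$. Hence $H_\beta(f)\ge f^2/C$. Also $G_\beta(f)\ge f$. So $\Psi_\beta(f)\le\Psi_\beta(0)=0$ and (3) imply $\|f\|_{L^2}^2\le C\|f\|_{L^2}$. By (2) and (3),
$$\|f\|_{L^2}\le C,\qquad f\ge-C_1,\qquad\operatorname{osc}_Pf^{[h]}\le Ch^{n/(n+1)}\quad(h\geq1).$$

By Theorem A, $f^{[k]}=f$ on $P$ for large $k$. Put $w=G_\beta(f)-G_\beta(f^{[h]})$. Since $H_\beta'\ge-C_1G_\beta'$ on $[-C_1,\infty)$, Lemma 1(b) gives
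$$0\ge\Psi_\beta(f)-\Psi_\beta(f^{[h]})\ge\sigma(w)-C_1\int_Pw\,d\mu\ge\big(1-Ch^{-1/(n+1)}\big)\sigma(w).$$
For a fixed large $h$ this forces $\sigma(w)=0$, and then $w=0$ by Lemma 1(b). So the functions $f_T$, $1\le T<\infty$, are uniformly Lipschitz and uniformly bounded.

**Convergence.** Any uniform subsequential limit as $T\to\infty$ minimizes $\Psi$ among Lipschitz convex functions. Since $\Psi(g^{[h]})\to\Psi(g)$, it minimizes $\Psi$ among all lsc convex functions. By strict convexity it is the unique minimizer $f_\infty$. First variation shows that $f_\infty$ is critical with parameters $(0,1,0)$.

Put $g=f_T-f_\infty$. Criticality of $f_\infty$ and minimality of $f_T$ give
$$\tfrac12\|g\|_{L^2}^2\le\Psi(f_T)-\Psi(f_\infty)\le(\Psi-\Psi_\beta)(f_T)-(\Psi-\Psi_\beta)(f_\infty)\le C\beta\|g\|_\infty.$$
By the Lipschitz bound, $|g|\ge\frac12\|g\|_\infty$ on a homothetic copy of $P$ of ratio $\|g\|_\infty/C$. Thus $\|g\|_\infty^{n+2}\le C\|g\|_{L^2}^2$, and $\|g\|_\infty\le C\beta^{1/(n+1)}$.

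Finally, $\nu(1)=0$ gives $\int_Pf_T\,d\mu=-S+O(\beta)$. Together with $\int_Pe^{\beta f_T}d\mu=Ve^{-\beta c_T}$, this gives $c_T=S/V+O(\beta)$. ∎

**Lemma 2 (stability).** Let $(P_i,\sigma_i)$ and $(P,\sigma)$ be admissible with common data. Suppose $P_i\to P$ in Hausdorff distance, $\sigma_i\to\sigma$ weakly, and $T_i\to T\in\mathbb R$. Then the constants $c_{T_i}$ of $P_i$ converge to the constant $c_T$ of $P$. Any sequence of optimizers, suitably extended to $\mathbb R^n$, has a subsequence converging locally uniformly to an extension of an optimizer on $P$. The minimizers of $\Psi$ converge in the same sense.

*Proof.* Extend the functions by their envelopes, using the uniform Lipschitz constants of Theorems A and B, and apply Arzelà–Ascoli. All integrals pass to the limit. A minimizer on $P$, extended in the same way and renormalized when necessary, is a competitor on $P_i$ whose energy converges to the minimum on $P$. So every limit is a minimizer. ∎

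## 4. Affine pieces of critical functions

From now on $n=2$, and $P$ is a polygon with constant positive density on each edge.

We use the Cartier–Fell–Meyer theorem [CFM]. It states that if finite positive measures $\nu_\pm$ on $P$ satisfy $\nu_-(\phi)\le\nu_+(\phi)$ for all continuous convex $\phi$, then $\nu_+=\int\pi_x\,d\nu_-(x)$ for a measurable family of probability measures $\pi_x$ on $P$ with barycentre $x$.

The next lemma adapts Székelyhidi's argument [Sz, §4]. It does not assume that $f$ is piecewise affine.

**Lemma 3.** Let $f$ be critical, with measure $\nu$. Let $L\le f$ be affine, and suppose $K=\{f=L\}$ has nonempty interior. Then $\nu(1_K\phi)\ge0$ for every continuous convex $\phi$ on $P$, with equality for affine $\phi$. Moreover, $K$ has no extreme point in $O=P^\circ\cap\{c-\tau f>0\}$.

*Proof.* Apply the theorem to the Jordan decomposition $\nu=\nu_+-\nu_-$. Note that $\nu_-\ll\mu$. Since $\nu(f)=0$, Jensen's inequality gives $\pi_x(f)=f(x)$ for $\nu_-$-almost every $x\in P^\circ$. For such $x$ and any affine support $L^x$ of $f$ at $x$, the measure $\pi_x$ is concentrated on $\{f=L^x\}$. In particular, $\pi_x(K)=1$ if $x\in K$.

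Let $K'$ be the interior of $K$ relative to $P$, and suppose $x\notin K$. Then $\{f=L^x\}$ misses $K'$. Otherwise $f$ would be affine on a segment from a point of $K'$ to $x$, and equal to $L$ on an initial part of that segment, forcing $x\in K$.

The set $K\setminus K'$ has zero area and meets each edge of $P$ in at most two points. So it is $\nu_+$-null. It follows that $\pi_x(K)=0$ for $\nu_-$-almost every $x\notin K$. Therefore
$$\nu_+(1_K\phi)=\int_K\pi_x(\phi)\,d\nu_-(x)\ge\nu_-(1_K\phi).$$
For affine $\phi$, apply this to $\pm\phi$.

Suppose $K$ has an extreme point in $O$. Exposed points are dense among extreme points (Straszewicz's theorem), so $K$ has an exposed point in $O$. Hence there is an affine $\ell$ with $\emptyset\ne K\cap\{\ell>0\}\subset O$. Then $\nu(1_K\max(\ell,0))<0$, a contradiction. ∎

## 5. Two ruled models

Let $\sigma_*$ be length measure on the two boundary half-axes of the quadrant $[0,\infty)^2$. For $\xi,\eta>0$ put
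$$\ell_{\xi,\eta}(x,y)=1-x/\xi-y/\eta,\qquad\Delta_{\xi,\eta}=[0,\infty)^2\cap\{\ell_{\xi,\eta}\ge0\}.$$
We consider two sets of parameters:
$$\text{Model I: }(\beta,\tau,c)=(1,0,1),\qquad\text{Model II: }(\beta,\tau,c)=(0,1,0).$$
They correspond to $T=0$ and $T=\infty$. The construction is in the spirit of Székelyhidi's trapezium foliated by segments [Sz, §4]. In that example the optimal function is affine, whereas here it is curved.

**Lemma 4.** For each model there are smooth functions $a,b,r,g_0,g_1,Z$ on an interval $I=[-s_0,s_0]$, $s_0>0$, with $a,b>0$, $r>1$ and
$$a'=a,\quad b'=rb,\quad g_0'=g_0-Z,\quad g_1'=r(g_1-Z),\quad\kappa:=-Z'>0,\tag{7}$$
such that the following holds. For $0\le t\le1$ put
$$j=1-t+rt,\qquad f_*=(1-t)g_0+tg_1,\qquad A_*=c-\tau f_*.$$
Then $A_*>0$, and for every $s\in I$ the measure
$$\nu_s=e^{\beta f_*}\big(a\,\delta_0+rb\,\delta_1-ab\,A_*\,j\,dt\big)$$
on $[0,1]$ annihilates affine functions of $t$.

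*Proof.* The conditions $\nu_s(1-t)=\nu_s(t)=0$ say that $b=12/M_0$ and $a=12r/M_1$, where
$$M_0=12\int_0^1(1-t)e^{\beta(f_*-g_0)}A_*j\,dt,\qquad M_1=12\int_0^1te^{\beta(f_*-g_1)}A_*j\,dt.$$
These are smooth functions of $(g_0,g_1,r)$. Define $a$ and $b$ by these formulas. The equations $b'=rb$ and $a'=a$ become
$$M_0'=-rM_0,\qquad M_1'=(r'/r-1)M_1.\tag{8}$$

After substituting $g_0'$ and $g_1'$ from (7), the system (8) is linear in $(Z,r')$. Where it is nonsingular, it determines $Z$ and $r'$ as smooth functions of $(g_0,g_1,r)$. This gives an autonomous ODE for $(g_0,g_1,r)$. Its solutions satisfy
$$M_0''=(r^2-r')M_0,\qquad M_1''=(r''-2r'+r)M_1/r.\tag{9}$$
It remains to find initial values at which (8) is nonsingular, $r>1$, $A_*>0$ and $\kappa>0$. All decimals below are exact.

*Model I.* With $z=g_1-g_0$,
$$M_0=4+2r+(1+r)z+\tfrac{2+3r}{10}z^2+O(z^3),\qquad M_1=2+4r-(1+r)z+\tfrac{3+2r}{10}z^2+O(z^3).$$
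Start at $(g_0,g_1,r)=(0,0,2)$. There $M_0=8$, $M_1=10$ and $z'=-Z$. System (8) reads
$$2r'+3z'=-16,\qquad r'+3z'=10.$$
It is nonsingular, with $r'=-26$ and $z'=12$. Thus $Z=-12$, $g_0'=12$ and $g_1'=24$. System (9) reads
$$2r''+3z''-624+230.4=240,\qquad4r''-3z''+624+201.6=5(r''+54).$$
Hence $r''=78$ and $z''=159.2$. By (7),
$$z''=r'(g_1-Z)+r(g_1'+\kappa)-(g_0'+\kappa)=-276+\kappa.$$
So $\kappa(0)=435.2>0$.

*Model II.* Here
$$M_0=-(3+r)g_0-(1+r)g_1,\qquad M_1=-(1+r)g_0-(1+3r)g_1.$$
Start at $(g_0,g_1,r)=(-3,-1,3)$. There $A_*=3-2t>0$ and $M_0=M_1=22$. System (8) reads
$$18Z+4r'=-96,\qquad34Z-\tfrac43r'=-64.$$
It is nonsingular, with $Z=-2.4$ and $r'=-13.2$. By (7),
$$g_0'=-0.6,\quad g_1'=4.2,\quad g_0''=-0.6+\kappa,\quad g_1''=-5.88+3\kappa.$$
System (9) reads
$$122.16-18\kappa+4r''=488.4,\qquad378-34\kappa+6r''=\tfrac{22}3(r''+29.4).$$
Equivalently, $4r''-18\kappa=366.24$ and $4r''+102\kappa=487.2$. So $\kappa(0)=1.008>0$. ∎

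Fix one of the models. The map
$$p(s,t)=\big((1-t)a(s),\,tb(s)\big)$$
is a diffeomorphism from $I\times[0,1]$ onto a convex quadrilateral $Q$, with Jacobian $abj$. Call $\Lambda_s=p(\{s\}\times[0,1])$ a *leaf*. The leaves have distinct slopes, since $(b/a)'>0$. We regard $f_*$ as a function on $Q$ and $\nu_s$ as a measure on $\Lambda_s$. On $Q$,
$$\nu_*:=e^{\beta f_*}(\sigma_*-A_*\mu)=\int_I\nu_s\,ds.$$

For a function $\phi$, let $\hat\phi$ be the function that is affine on each leaf and agrees with $\phi$ at its two ends. Since $\nu_s(\hat\phi)=0$,
$$\nu_s(\phi)=\int_0^1(\hat\phi-\phi)\,e^{\beta f_*}A_*\,abj\,dt.\tag{10}$$
This is nonnegative if $\phi$ is convex on $\Lambda_s$, and positive if $\phi$ is strictly convex there.

Put $\ell_s=\ell_{a(s),b(s)}$ and
$$L_s(x,y)=Z+(g_0-Z)x/a+(g_1-Z)y/b.$$
Then $L_s=f_*$ on $\Lambda_s$, and (7) gives
$$\partial_sL_s=-\kappa\,\ell_s.\tag{11}$$
On $\Lambda_s$, the function $\ell_\theta$ has the sign of $\theta-s$. So $L_\theta<L_s$ there for $\theta\ne s$. Thus $f_*=\max_{s\in I}L_s$ is convex, and $\{f_*=L_s\}=\Lambda_s$.

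## 6. Critical functions near a model are nowhere affine

Put $N=p([-s_0/2,s_0/2]\times[0,1])$. Let $x_*$ be the midpoint of $\Lambda_0$, and let $B\subset N^\circ$ be a closed disc centred at $x_*$. Fix $R$ with $Q\subset[0,R)^2$.

**Proposition 5.** There is $\varepsilon>0$ with the following property. Suppose that

- $P$ is a polygon with $N\subset P\subset[0,R]^2$, and $\sigma=\sigma_*$ on its edges along the axes;
- $f$ is critical on $(P,\sigma)$, with parameters $(\tilde\beta,\tilde\tau,\tilde c)$ within $\varepsilon$ of those of the model;
- $|f-f_*|\le\varepsilon$ on $B$, and $\tilde c-\tilde\tau f>0$ on $N$.

Then $f$ is nowhere affine on the disc of radius $\varepsilon$ about $x_*$.

*Proof.* Suppose not, and take counterexamples $P_k,f_k$ for $\varepsilon=1/k$, with parameters $(\beta_k,\tau_k,c_k)$. There are affine functions $L^k\le f_k$ whose contact sets $K_k$ have nonempty interior and contain points tending to $x_*$.

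**Step 1: the shape of $K_k$.** Since $f_k\to f_*$ uniformly on $B$ and $f_*$ is smooth, $L^k\to L_0$. Any Hausdorff limit of the $K_k$ is a convex subset of the quadrant that contains $x_*$ and meets $B^\circ$ only in $\Lambda_0$. Hence it is contained in $\Lambda_0$.

For large $k$, Lemma 3 now shows that all extreme points of $K_k$ lie on the axes. So $K_k$ is the closure of
$$\Delta_{\bar\xi_k,\bar\eta_k}\setminus\Delta_{\xi_k,\eta_k},\qquad\xi_k\le\bar\xi_k,\quad\eta_k\le\bar\eta_k.$$
The two points $(\xi_k,\eta_k)$ and $(\bar\xi_k,\bar\eta_k)$ are distinct, and both tend to $o=(a(0),b(0))$.

**Step 2: a function of two variables.** On the quadrant put
$$\lambda^k=e^{\beta_kL^k}\big(\sigma_*-(c_k-\tau_kL^k)\mu\big).$$
On $K_k$ this agrees with the measure associated with $f_k$. Define
$$\Gamma_k(\xi,\eta)=\int(1_{\Delta_{\xi,\eta}}-1_{\Delta_{\xi_k,\eta_k}})\,\ell_{\xi,\eta}\,d\lambda^k.$$
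Rescaling each triangle to the standard one shows that this expression is jointly smooth in $(\xi,\eta)$, $(\xi_k,\eta_k)$, the parameters, and the coefficients of $L^k$. So $\Gamma_k\to\Gamma$ in $C^\infty$ near $o$. Here $\Gamma$ and its measure $\lambda$ are defined in the same way from $o$, $L_0$ and $(\beta,\tau,c)$.

Since $\ell_{\xi,\eta}$ vanishes on the moving side of the triangle,
$$\nabla\Gamma_k(\xi,\eta)=\int(1_{\Delta_{\xi,\eta}}-1_{\Delta_{\xi_k,\eta_k}})\,(x/\xi^2,\,y/\eta^2)\,d\lambda^k,\tag{12}$$
and likewise for $\Gamma$.

On the rectangle $[\xi_k,\bar\xi_k]\times[\eta_k,\bar\eta_k]$ we have $\Gamma_k=\lambda^k(1_{K_k}\max(\ell_{\xi,\eta},0))$. Lemma 3 and (12) therefore give:

(∗) $\Gamma_k\ge0$ on this rectangle, and both $\Gamma_k$ and $\nabla\Gamma_k$ vanish at $(\xi_k,\eta_k)$ and at $(\bar\xi_k,\bar\eta_k)$.

**Step 3: expansion of $\Gamma$.** Differentiate (12) and use $\nu_0(t)=0$. With all model quantities evaluated at $s=0$,
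$$\Gamma_{\eta\eta}(o)=\frac1b\Big(e^{\beta g_1}-a\int_0^1t^2A_*e^{\beta f_*}dt\Big)=\frac a{rb}\int_0^1t(1-t)A_*e^{\beta f_*}dt>0.\tag{13}$$

Put $j_0=j(0,t)$ and $d=f_*-L_0$. From the definition of $\ell_s$ and from (11),
$$\ell_s(p(\theta,t))=(s-\theta)j_0+O(s^2+\theta^2),\qquad d(p(\theta,t))=\tfrac12\kappa(0)\theta^2j_0+O(\theta^3).$$
On $Q$ we have $\lambda=e^{-\beta d}\nu_*-\tau d\,e^{\beta L_0}\mu$. Thus $\lambda=\int\lambda_\theta\,d\theta$ on $Q$, where, as measures in $t$ and in total variation,
$$\lambda_\theta=\nu_\theta-\tfrac12\kappa(0)\theta^2j_0\,\omega+O(\theta^3),\qquad\omega=\beta\nu_0+\tau\,(e^{\beta f_*}abj)|_{s=0}\,dt.$$
The measure $\nu_\theta$ annihilates $y$ and $\ell_s$. Integrating in $\theta$ from $0$ to $s$ gives
$$\Gamma_\eta(a(s),b(s))=O(s^3),\qquad\Gamma(a(s),b(s))=-\frac{\kappa(0)\,\omega(j_0^2)}{24}s^4+O(s^5).\tag{14}$$
Moreover $\omega(j_0^2)>0$. In Model II this is clear. In Model I it follows from (10), because $r>1$ makes $j_0^2$ strictly convex.

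**Step 4: the contradiction.** By (13) and the implicit function theorem, in a fixed neighbourhood of $o$ the zero sets of $\partial_\eta\Gamma_k$ and $\partial_\eta\Gamma$ are graphs $\eta=\chi_k(\xi)$ and $\eta=\chi(\xi)$, with $\chi_k\to\chi$ in $C^\infty$. Put
$$\gamma_k(\xi)=\Gamma_k(\xi,\chi_k(\xi)),\qquad\gamma(\xi)=\Gamma(\xi,\chi(\xi)).$$
By (13) and (14), $\chi(a(s))=b(s)+O(s^3)$ and $\gamma(a(s))=\Gamma(a(s),b(s))+O(s^6)$. Hence $\chi'(a(0))>0$ and $\gamma''''(a(0))<0$. For large $k$ we therefore have $\chi_k'>0$ and $\gamma_k''''<0$ on a fixed interval about $a(0)$.

By (∗), $\eta_k=\chi_k(\xi_k)$ and $\bar\eta_k=\chi_k(\bar\xi_k)$. In particular $\xi_k<\bar\xi_k$, and $\gamma_k$ and $\gamma_k'$ vanish at both points. For $\xi_k<\xi<\bar\xi_k$, the remainder formula for Hermite interpolation gives
$$\gamma_k(\xi)=\frac{\gamma_k''''(\zeta)}{24}(\xi-\xi_k)^2(\xi-\bar\xi_k)^2<0$$
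for some $\zeta\in(\xi_k,\bar\xi_k)$. Since $\chi_k$ is increasing, $(\xi,\chi_k(\xi))$ lies in the rectangle. This contradicts (∗). ∎

*Remark.* In Model II the crucial sign can also be checked directly, since $\Gamma$ is a rational function. With $\xi=a(0)(1+X)$ and $\eta=b(0)(1+Y)$,
$$\frac{24\,\Gamma}{a(0)b(0)}=\tfrac43(3X-Y)^2-\tfrac{63}5X^3-\tfrac35X^2Y+\tfrac75XY^2+\tfrac1{15}Y^3+\tfrac{63}5X^4-\tfrac1{15}Y^4+\cdots.$$
Minimizing in $Y$ gives $-10.08\,X^4+O(X^5)$, in agreement with (14).

## 7. Proof of Theorem C

The models carry no boundary measure on the two end leaves of $Q$. We first replace these leaves by edges with very long primitive normals, and then resolve the corners. The use of such edges to produce instability goes back to Donaldson [D].

Choose strictly monotone sequences $s_k^\pm\to\pm s_0$ in $I$ such that the leaves $\Lambda_{s_k^\pm}$ have rational slopes. Their primitive normals have lengths tending to infinity. Put $Q_k=p([s_k^-,s_k^+]\times[0,1])$. Its lattice measure is $\sigma_*|_{Q_k}+\sigma_k'$, where $\sigma_k'$ is carried by the two end leaves and has total mass $o(1)$.

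**Lemma 6.** Given $\varepsilon>0$, the following holds for all large $k$.

- In Model I, the constant $c_0$ of $Q_k$ is within $\varepsilon$ of $1$. Every optimizer on $Q_k$ at $T=0$ is, after adding a constant, within $\varepsilon$ of $f_*$ on $B$.
- In Model II, the minimizer of $\Psi$ on $Q_k$ is within $\varepsilon$ of $f_*$ on $B$, and is negative on $N$.

*Proof.* Integrals and norms are taken over $Q_k$.

**Model II.** Let $f_k$ be the minimizer. Expand $\Psi(f_k)\le\Psi(f_*)$, and use $\nu_*(f_*)=0$ and (3):
$$\nu_*(f_k)+\tfrac12\|f_k-f_*\|_{L^2}^2\le\sigma_k'(f_*-f_k)\le o(1)\big(1+\|f_k-f_*\|_{L^2}\big).$$
By (10), both $\|f_k-f_*\|_{L^2}$ and $\|\hat f_k-f_k\|_{L^1}$ tend to zero. Since $\hat f_k-f_*$ is affine on leaves, also $f_k-f_*\to0$ in $L^1(\sigma_*)$.

For convex functions, $L^1$ convergence implies locally uniform convergence in the interior. Apply this in the plane and on each axis. We get $f_k\to f_*$ uniformly on $B$, and at the four vertices of $N$. Since $f_*<0$, convexity gives $f_k<0$ on $N$ for large $k$.

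**Model I.** Let $u_k$ be any minimizer on $Q_k$, and let $c_{(k)}$ be the corresponding constant $c_0$. It suffices to show that $c_{(k)}\to1$, and that every such sequence $\log u_k$ has a subsequence converging uniformly on $B$ to $f_*$ plus a constant.

Put $u_*=e^{f_*}$ and $v_k=u_k/u_*$. The function $v_k$ is log-convex on each leaf. A multiple of $u_*$ is a competitor and $\nu_*(1)=0$, so $c_{(k)}\le1+o(1)$. By (10),
$$0\le\nu_*(v_k)=\sigma_*(u_k)-\mu(u_k)\le(c_{(k)}-1)\mu(Q_k).$$
Hence $c_{(k)}\to1$ and $\|\hat v_k-v_k\|_{L^1}\to0$.

Let $\alpha_k(s)$ and $\bar\alpha_k(s)$ be the end values of $v_k$ on $\Lambda_s$. On this leaf $\hat v_k-v_k$ is concave and nonnegative. By log-convexity, its midpoint value is at least $\frac12(\sqrt{\alpha_k}-\sqrt{\bar\alpha_k})^2$. Therefore $\int(\sqrt{\alpha_k}-\sqrt{\bar\alpha_k})^2ds\to0$. Since $\int(\alpha_k+\bar\alpha_k)\,ds$ is bounded, Cauchy–Schwarz gives $\int|\alpha_k-\bar\alpha_k|\,ds\to0$.

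Thus $\|v_k-\alpha_k(s)\|_{L^1}\to0$. Along a subsequence, $u_k\mu|_{Q_k}$ converges weakly on $Q$ to a measure of the form
$$\mathfrak m=u_*\,j\,dt\,d\zeta(s),$$
where $\zeta$ is a nonzero finite positive measure on $I$.

*No mass escapes to the end leaves.* For small $\delta>0$ and $i=1,2,3$, consider the parallelograms
$$\Pi_{k,i}=\{p(s_k^+,t)+y(1,1):\ i/5\le t\le(i+1)/5,\ |y|\le\delta\}.$$
Their intersections with $Q_k$ are equally spaced translates of each other. Let $m_{k,i}$ be the integral of $u_k$ over $\Pi_{k,i}\cap Q_k$. Log-convexity and Cauchy–Schwarz give $m_{k,2}^2\le m_{k,1}m_{k,3}$.

The boundaries of the limiting parallelograms meet every leaf in a finite set, so they are $\mathfrak m$-null. Letting $k\to\infty$ and then $\delta\to0$ gives
$$\zeta(\{s_0\})^2(n_2^2-n_1n_3)\le0,\qquad n_i=\int_{i/5}^{(i+1)/5}(u_*j)(s_0,t)\,dt.$$
Here $n_i$ is an exponential in $i$ times a positive affine function of $i$, which is nonconstant because $r>1$. So $n_2^2>n_1n_3$, and $\zeta(\{s_0\})=0$. The same argument applies at $-s_0$. In particular $\mathfrak m(Q^\circ)>0$.

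*Identification of the limit.* The nonnegative convex functions $u_k$ have bounded integrals. So a further subsequence converges locally uniformly on $Q^\circ$ to a log-convex $u\ge0$, with $u\mu=\mathfrak m$ there. Since $u\not\equiv0$, log-convexity forces $u>0$. The form of $\mathfrak m$ gives
$$\log u=f_*+\psi(s),$$
with $\psi$ locally Lipschitz.

The convex function $\log u$ is affine on each open leaf. So an affine support at one point of that leaf is a support along the whole leaf. Wherever $\psi'(s)$ exists, it follows that
$$\nabla\log u=\nabla L_s+\frac{\psi'(s)}{j(s,t)}\Big(\frac1a,\frac1b\Big)$$
is independent of $t$. Since $r>1$, this forces $\psi'(s)=0$. Hence $\psi$ is constant. ∎

### Passing to Delzant polygons

Take $\varepsilon<1$ as in Proposition 5. Fix $k$ so large that $|s_k^\pm|>s_0/2$ and Lemma 6 holds with $\varepsilon/2$.

The normal fan of $Q_k$ has a unimodular refinement $\Sigma$, and every complete rational fan in the plane is the normal fan of a polygon (see [CLS]). Let $P'$ have normal fan $\Sigma$. The Minkowski sums $Q_k+i^{-1}P'$ also have normal fan $\Sigma$. Perturb their support numbers slightly to make them rational. Then translate them so that the edges with inner normals $(1,0)$ and $(0,1)$ lie on the axes.

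This gives rational Delzant polygons $P_i\to Q_k$ with the fixed normal fan $\Sigma$. They have common data. Their extra edges shrink to points, so their lattice measures converge weakly to that of $Q_k$. For large $i$ we have $N\subset P_i\subset[0,R]^2$.

*Model II.* By Lemma 2, we can fix $i$ so that $f_\infty$ on $P_i$ is negative on $N$ and within $2\varepsilon/3$ of $f_*$ on $B$. Recall that $f_T$ is critical with parameters $(1/T,1,0)$. By Theorem B, it satisfies the hypotheses of Proposition 5 for all sufficiently large $T$, including $T=\infty$.

*Model I.* We claim that, for some $i$, every optimizer on $P_i$ with $|T|\le1/i$ satisfies the hypotheses of Proposition 5 after adding a constant. Otherwise choose, for each $i$, an optimizer $q_i$ at a temperature $|T_i|\le1/i$ that does not.

By Lemma 2, a subsequence converges uniformly to an optimizer $q$ on $Q_k$ at $T=0$, and the constants $c_{T_i}$ converge to $c_{(k)}$. By Lemma 6 there is $C_0$ with $|q+C_0-f_*|\le\varepsilon/2$ on $B$. The function $q_i+C_0$ is critical with parameters $(1,T_i,c_{T_i}+T_iC_0)$. Moreover $c_{T_i}-T_iq_i\to c_{(k)}>0$ uniformly. So the hypotheses hold for large $i$ in the subsequence, a contradiction.

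### Scaling

With lattice measures, dilation by $m>0$ gives
$$E_T^{mP}\big(u(\cdot/m)\big)=m\,E_{mT}^P(u),\qquad f_\infty^{mP}=m^{-1}f_\infty^P(\cdot/m).$$
A sufficiently large and divisible integer $m$ turns the polygon from Model II into a lattice polygon for which the conclusion holds on $[T_0,\infty]$. This proves (1).

Clearing denominators in the polygon from Model I proves the first assertion of (2). Taking $m$ small and rational proves the second. ∎

## 8. Proof of Proposition D

Let $W$ be the even function on $[-3,3]$ that is affine between consecutive integers, with
$$W(0)=W(1)=24,\qquad W(2)=23,\qquad W(3)=12.$$
It is concave. Put $P=\{|x|\le3,\ |y|\le W(x)\}$.

Give both the upper and the lower boundary the measure $\varsigma(x)\,dx$. Here $\varsigma$ is even and equals $24,\varsigma_1,\varsigma_2$ on $(0,1),(1,2),(2,3)$ respectively. Give each vertical edge a uniform measure of mass $2\alpha$. Choose $\varsigma_1,\varsigma_2$ so that the measure
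$$\omega=e^{\alpha x}\big((\varsigma-W)\,dx+\alpha\delta_3\big)\quad\text{on }[1,3]$$
annihilates $1$ and $x$.

At $\alpha=0$ this linear system is nonsingular, with solution $(49/2,\,33/2)$. Fix $\alpha>0$ so small that the solution satisfies $\varsigma_1>24$ and $12<\varsigma_2<23$. Then $\varsigma\ge W/2$.

For some $x_0\in(2,3)$, the measure $\omega$ is positive on $(1,2)$, negative on $(2,x_0)$ and positive on $(x_0,3]$. Subtracting from a convex $\phi$ its affine interpolant at $2$ and $x_0$ shows that $\omega(\phi)\ge0$.

By Theorem A it suffices to consider continuous states $u$. Put
$$v(x)=u(x,0),\qquad\bar v(x)=\tfrac12\big(u(x,W(x))+u(x,-W(x))\big)\ge v(x).$$
Convexity gives $\int_{-W}^Wu\,dy\le W(v+\bar v)$. It also shows that the vertical edges contribute at least $2\alpha(v(3)+v(-3))$ to $\sigma(u)$. Hence
$$\tfrac12\big(E_0(u)-V\big)\ge\int_{-3}^3\Big(\varsigma-\frac W2\Big)(\bar v-v)\,dx+\omega\big(e^{-\alpha x}v(x)\big)+\omega\big(e^{-\alpha x}v(-x)\big)\ge0.$$
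The last inequality holds because the functions $e^{-\alpha x}v(\pm x)$ are log-convex, hence convex.

Equality holds for every state $u=e^{q(x)}$ in which $q$ is convex, with slope $\alpha$ on $[1,3]$ and slope $-\alpha$ on $[-3,-1]$. These states form an infinite-dimensional family of minimizers. The family contains $q=\alpha|x|+\text{const}$, which is not $C^1$. ∎
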